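\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pd}{\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cut}{maxcut}

\title[Rapid mixing on linear hypergraphs]{Rapid mixing of monotone constraints and two-spin systems on linear hypergraphs}
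\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Glauber dynamics on the solutions of an arbitrary system of monotone Boolean constraints on an $n$-vertex linear hypergraph has relaxation time $O(n)$, provided that the violation probabilities of the constraints at each vertex sum to at most an absolute constant. This condition does not involve the widths of the constraints, reaches beyond the Lov\'asz local lemma by a factor of the width, and matches the known hardness bound up to the constant. We also find the exact large-degree computational threshold on linear hypergraphs for every soft non-ferromagnetic two-spin interaction, of any arity, with arbitrary external fields.
\end{abstract}
\maketitle

\section{Introduction}

This paper asks when a two-spin system on a hypergraph can be sampled, and its partition function approximated, in polynomial time. We treat \emph{linear} hypergraphs, where two hyperedges have at most one common vertex, and we allow general constraints of unbounded width.

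On graphs there is a precise answer for the hardcore model. Weitz~\cite{weitz} gave an approximation scheme in the uniqueness region of the regular tree, and the problem is NP-hard outside it~\cite{sly,slysun}. Hypergraphs behave differently. Hermon, Sly and Zhang~\cite{hsz} proved that the Glauber dynamics for independent sets in a $k$-uniform hypergraph of maximal degree $\Delta$ mixes in $O(n\log n)$ steps if $\Delta\le c2^{k/2}$, which matches the hardness bound of~\cite{bgggs} up to a constant. They reached $c2^k/k^2$ on linear hypergraphs and $c2^k/k$, the order of the tree uniqueness threshold, on random regular ones. They also pointed to general two-spin systems on hypergraphs as an open problem. Qiu and Wang~\cite{qw} later proved hardness on linear hypergraphs for $\Delta\ge5\cdot2^{k-1}+1$, leaving a gap of order $k^2$ even for independent sets.

For general constraints the known results take the form of a local lemma. Suppose that each constraint fails with probability at most $p$ and overlaps at most $D$ others. Liu, Wang, Yin, Zhang and Zhou~\cite{lwyzz} count and sample the solutions when $4ep(D+1)^2\le1$; see also Achlioptas~\cite{ach} and Jain, Mizgerd and Pham~\cite{jmp}. These results allow arbitrary constraints and overlaps. On a regular linear hypergraph they require $p\lesssim(k\Delta)^{-2}$, and the local lemma itself requires $p\lesssim(k\Delta)^{-1}$. We show that for monotone constraints the correct condition is $p\lesssim\Delta^{-1}$.

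A \emph{monotone system} on a hypergraph $G=(V,F)$ assigns to each hyperedge $a$, with vertex set $\pd a$, a nonempty down-set $A_a\subseteq\{0,1\}^{\pd a}$ (a set closed under changing ones to zeros). Let $\Omega$ be the set of $x\in\{0,1\}^V$ with $x_{\pd a}\in A_a$ for all $a$. Given a product measure $\nu$, put
\[
 \pi\equiv\nu(\,\cdot\mid\Omega),\qquad p_a\equiv\nu(x_{\pd a}\notin A_a).
\]
We write $\pd v$ for the set of hyperedges containing $v$. The spectral gap $\gap(\pi)$ of the Glauber dynamics is normalized to equal $1$ for product measures, so that the relaxation time is $n/\gap(\pi)$ steps, where $n\equiv|V|$.

\begin{thm}\label{t:main}
There is an absolute constant $c>0$ such that the following hold for every monotone system on a linear hypergraph, whatever the degrees and the sizes of the hyperedges.
\begin{enumerate}[1.]
\item If $\nu$ is uniform and $\sum_{a\in\pd v}p_a\le c$ for all $v$, then $\gap(\pi)\ge1/2$. In particular the Glauber dynamics mixes in $O(n^2)$ steps.
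\item For every product measure $\nu$, \ $\gap(\pi)\ge1-\max_v\sum_{a\in\pd v}\sqrt{p_a}$.
\end{enumerate}
\end{thm}

This yields a fully polynomial-time randomized approximation scheme (FPRAS) which accesses the constraints only through membership queries.

\begin{cor}\label{c:fpras}
There is an FPRAS for $\nu(\Omega)$ for monotone systems on linear hypergraphs satisfying the condition of Part~1. For each fixed $s<1$, the same holds for systems with $\nu(x_v=1)\le1/2$ and $\sum_{a\in\pd v}\sqrt{p_a}\le s$ for all $v$.
\end{cor}

Both conditions are optimal up to constants unless $\mathrm{NP}=\mathrm{RP}$. By~\cite{qw}, $c$ cannot exceed $5/2$. The hardcore model on graphs is hard above a fugacity asymptotic to $e/\Delta$~\cite{slysun}, so $s$ cannot exceed $e$. Linearity cannot be dropped from Part~1, by~\cite{bgggs}. Nor can monotonicity, since forbidding the middle layer of a single hyperedge disconnects the state space.

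For example, Part~2 gives an FPRAS for systems of packing constraints
\[
 \sum_{v\in\pd a}\alpha_{av}x_v\le\frac12\sum_{v\in\pd a}\alpha_{av}+\Big(\log(2\Delta)\sum_{v\in\pd a}\alpha_{av}^2\Big)^{1/2},\qquad\alpha_{av}\ge0,
\]
of any width on a linear hypergraph, since Hoeffding's inequality gives $p_a\le(2\Delta)^{-2}$. It also counts the subgraphs of a simple graph in which the edge set at each vertex must lie in an arbitrary down-set of density at least $0.76$. For independent sets, where $p_a=2^{-k}$, Part~1 closes the gap between~\cite{hsz} and~\cite{qw} up to a constant, and passes the uniqueness threshold by a factor of order $k$.

\begin{cor}\label{c:is}
If $\Delta+1\le c2^k$, then the Glauber dynamics for uniform independent sets has $\gap(\pi)\ge1/2$ on every $k$-uniform linear hypergraph of maximal degree $\Delta$. The same bound holds with high probability on the random $\Delta$-regular $k$-uniform hypergraph.
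\end{cor}

For soft interactions we can locate the threshold exactly. Identify a function $\Phi:\{0,1\}^k\to\R$ with its multilinear extension to $[0,1]^k$, and set
\begin{equation}\label{e:tau}
 \tau(\Phi)\equiv\max_{m\in[0,1]^k}\lambda_{\max}\Big(\sqrt{m_i(1-m_i)\,m_j(1-m_j)}\;\pd_i\pd_j\Phi(m)\Big)_{i,j\le k}.
\end{equation}
Call $\Phi$ \emph{ferromagnetic} if $\pd_i\pd_j\Phi\ge0$ on $\{0,1\}^k$ for all $i,j$. Given a $k$-uniform linear hypergraph of maximal degree at most $\Delta$, with the vertices of each hyperedge ordered, and external fields $h_v\in\R$, consider
\begin{equation}\label{e:soft}
 \pi(x)=\frac1Z\exp\Big(\frac b\Delta\sum_{a\in F}\Phi(x_{\pd a})+\sum_{v\in V}h_vx_v\Big).
\end{equation}
In algorithmic statements the hypergraph and the fields are the input, and all parameters are rational.

\begin{thm}\label{t:soft}
Fix $k\ge2$, $\Phi:\{0,1\}^k\to\R$ and $b>0$. The following hold for all sufficiently large $\Delta$.
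\begin{enumerate}[1.]
\item If $b\tau(\Phi)<1$, then $\gap(\pi)\ge(1-b\tau(\Phi))/2$ for every input, and $Z$ has an FPRAS.
\item If $b\tau(\Phi)>1$ and $\Phi$ is not ferromagnetic, then for some $c'>0$ it is NP-hard to approximate $Z$ within a factor $e^{c'n}$.
\end{enumerate}
\end{thm}

We will see that $\tau(\Phi)\le2\|\Phi\|_\infty$ for every $k$. By comparison, Dobrushin's condition, in the form given by Simon~\cite{simon}, requires $b(k-1)\|\Phi\|_\infty<1$.

Our results have two limitations. First, we bound the relaxation time, and this gives a mixing time of $O(n^2)$ where~\cite{hsz} obtain $O(n\log n)$ in their range. Second, we use linearity throughout. We expect Part~2 of Theorem~\ref{t:main} to hold for arbitrary overlaps, with a constant in front of the sum, but we have not proved this. For independent sets that condition would read $\Delta\le c2^{k/2}$, as in~\cite{hsz}.

\subsection{Proof Outline}

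The first step reduces the problem to a single hyperedge. We square the generator and group the cross terms by hyperedges. This is the local gap method of Knabe~\cite{knabe}, also known as the integrated Bochner method~\cite{bcdp}, which has recently been applied to spin systems in~\cite{gjmpps,chenliu,lio,leakeli}. On a linear hypergraph each cross term belongs to at most one hyperedge, so the amounts by which the local gaps fall short of $1$ simply add up at each vertex. Linearity and monotonicity also ensure that conditioning on the outside of a hyperedge never raises its violation probability. This is done in Section~\ref{s:prelim}.

What remains is the random walk on the cube censored to a down-set of measure $1-p$, a chain introduced by Ding and Mossel~\cite{dm}. We need its gap to be very close to $1$, uniformly in the dimension. Fei and Ferreira Pinto~\cite{ffp} proved the bound $1-\sqrt p$ for the uniform measure. In Section~\ref{s:weak} we give a short proof, following their plan, for all product measures.

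In Section~\ref{s:uniform} we improve their bound to $1-O(p)$ for the uniform measure. This is the main new estimate. We show that a function orthogonal to the affine functions has Rayleigh quotient at least $5/4$. Its coupling to the affine functions is a sum over the boundary of the down-set. That boundary can be very rough, but all of it faces upwards, and this lets us bound the coupling by $O(\sqrt p)$ through a summation by parts. The gap then moves only by the square of the coupling.

Section~\ref{s:soft} proves Theorem~\ref{t:soft}, by a similar splitting for the gap and a reduction from MAX-CUT for the hardness. The counting algorithms are in Section~\ref{s:count}.

\section{Preliminaries}\label{s:prelim}

\subsection{Definition of model}

Let $\nu$ be a product measure on $\{0,1\}^V$ with $q_v\equiv\nu(x_v=1)\in(0,1)$. Both of our models have the form
\[
 \pi(x)\propto\nu(x)\prod_{a\in F}\psi_a(x_{\pd a}),
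\]
with $\psi_a=\one_{A_a}$ or $\psi_a=e^{\Phi_a}$. In the second case the fields are absorbed into $\nu$. Let $\Omega$ be the support of $\pi$, and let $x^{v,i}$ denote $x$ with its value at $v$ set to $i$.

A step of the Glauber dynamics resamples a uniformly chosen vertex from its conditional law. Define
\[
 D_vf\equiv f-\pi(f\mid x_{V\setminus\{v\}}),\qquad L\equiv\sum_{v\in V}D_v.
\]
Each $D_v$ is an orthogonal projection of $L^2(\pi)$. The transition matrix is $I-L/n$, which is positive semidefinite and, in both models, irreducible. We let $\gap(\pi)$ be the smallest nonzero eigenvalue of $L$, or $\infty$ if $|\Omega|=1$. Equivalently, it is the largest constant for which
\[
 \gap(\pi)\Var_\pi f\le\sum_v\pi\big((D_vf)^2\big)\quad\text{for all }f.
\]
By the usual spectral bound~\cite[Chapter~12]{lp}, the chain started at $x$ is within total variation distance $\epsilon$ of $\pi$ after
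\begin{equation}\label{e:mix}
 \Big\lceil\frac n{\gap(\pi)}\log\frac1{\epsilon\,\pi(x)}\Big\rceil
\end{equation}
steps.

\subsection{Reduction to a single hyperedge}

For $a\in F$ and $x\in\Omega$, let $\pi_a^x$ be the conditional law of the spins on $\pd a$ given that the other spins agree with $x$.

\begin{ppn}\label{p:local}
Suppose that $G$ is linear and that $\gap(\pi_a^x)\ge1-\epsilon_a$ for all $a\in F$ and $x\in\Omega$. Then $\gap(\pi)\ge1-\max_v\sum_{a\in\pd v}\epsilon_a$.
\end{ppn}

\begin{proof}
If no hyperedge contains both $u$ and $v$, then $x_u$ and $x_v$ are independent given the other spins. Hence the projections $D_u$ and $D_v$ commute, and $D_uD_v\succeq0$. Every other pair $u\ne v$ lies in exactly one hyperedge. Writing $L_a\equiv\sum_{v\in\pd a}D_v$, we obtain
\[
 L^2=L+\sum_{u\ne v}D_uD_v\succeq L+\sum_{a\in F}(L_a^2-L_a).
\]
The operator $L_a$ is block diagonal, with one block for each configuration off $\pd a$, and each block is the operator $L$ of the corresponding measure $\pi_a^x$. So the nonzero eigenvalues of $L_a$ are at least $1-\epsilon_a$, and $L_a^2-L_a\succeq-\epsilon_aL_a$. It follows that
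\[
 L^2\succeq\sum_v\Big(1-\sum_{a\in\pd v}\epsilon_a\Big)D_v\succeq\Big(1-\max_v\sum_{a\in\pd v}\epsilon_a\Big)L.
\]
Apply this to an eigenfunction of $L$.
\end{proof}

\begin{lem}\label{l:fibre}
Consider a monotone system on a linear hypergraph. For each $a$ and $x$ there are a set $U\subseteq\pd a$ and a down-set $A\subseteq\{0,1\}^U$ with $\nu(A^c)\le p_a$ such that, under $\pi_a^x$, the spins on $\pd a\setminus U$ vanish and the spins on $U$ have law $\nu(\,\cdot\mid A)$.
\end{lem}

\begin{proof}
Any other constraint involves at most one vertex of $\pd a$. It is a down-set satisfied by $x$, so once the spins off $\pd a$ are fixed it either leaves that vertex free or forces it to be $0$. Let $U$ be the set of vertices that are not forced, and $A\equiv\{y:(y,0)\in A_a\}$. If $y\notin A$ then $(y,z)\notin A_a$ for every $z$, so $\nu(A^c)\le p_a$.
\end{proof}

\section{A weaker bound for all product measures}\label{s:weak}

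In this section and the next, $A\subseteq\{0,1\}^k$ is a nonempty down-set, $p\equiv\nu(A^c)$ and $\pi\equiv\nu(\,\cdot\mid A)$. We write $\E$ and $\P$ for expectation and probability under $\nu$.

\begin{ppn}\label{p:sqrt}
For every product measure $\nu$ we have $\gap(\pi)\ge1-\sqrt p$.
\end{ppn}

For uniform $\nu$ this is the theorem of Fei and Ferreira Pinto~\cite{ffp}. The idea of combining a directed Poincar\'e inequality with an approximate FKG inequality is theirs.

For $f:A\to\R$ and $x\in A$, let $\nabla_vf(x)\equiv f(x^{v,1})-f(x^{v,0})$ if $x^{v,1}\in A$, and $\nabla_vf(x)\equiv0$ otherwise. Then $D_vf=(x_v-q_v)\nabla_vf$. We use the unnormalized forms
\[
 \ip fg\equiv\E[\one_Afg],\qquad\|f\|^2\equiv\ip ff,\qquad\cE(f,g)\equiv\sum_v\ip{D_vf}{D_vg},\qquad\cE(f)\equiv\cE(f,f).
\]
Thus $\gap(\pi)$ is the infimum of $\cE(f)/\|f-\pi(f)\|^2$.

\subsection{Two inequalities for increasing functions}

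Let $\cM$ be the closed convex cone of increasing functions on $A$, and define
\[
 N_vf\equiv(x_v-q_v)\min(\nabla_vf,0),\qquad\cE^-(f)\equiv\sum_v\|N_vf\|^2.
\]
Then $\cE(f)=\cE^-(f)+\cE^-(-f)$. Since $A$ is a down-set, $\cE^-(f)=0$ if and only if $f\in\cM$.

\begin{lem}\label{l:directed}
For every $f$ we have $\dist(f,\cM)^2\le\cE^-(f)$.
\end{lem}

\begin{proof}
We first check that $\ip{N_ug}{N_vg}\ge0$ for every $g$ and $u\ne v$. Fix the other coordinates, so that the allowed values of $(x_u,x_v)$ form a down-set. If it omits $(1,0)$ or $(0,1)$, then one of $N_ug,N_vg$ vanishes. If it omits only $(1,1)$, then $N_ug\,N_vg$ vanishes except at $(0,0)$, where both factors are nonnegative. If it is the whole square, the conditional mean of $N_ug\,N_vg$ is
\[
 q_u(1-q_u)q_v(1-q_v)\cdot\nabla_v\min(\nabla_ug,0)\cdot\nabla_u\min(\nabla_vg,0).
\]
Each of the last two factors is either zero or of the sign of $\nabla_u\nabla_vg$. This proves the claim, and hence $\|\sum_vN_vg\|^2\ge\cE^-(g)$.

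The functional $\cE^-$ is continuously differentiable. Since $D_vN_vg=N_vg$, its gradient at $g$ is $2\sum_vN_vg$. So the gradient of $\sqrt{\cE^-}$ has norm at least $1$ at every $g\notin\cM$. Fix $\theta\in(0,1)$ and let $g$ minimize $\theta\|g-f\|+\sqrt{\cE^-(g)}$. If $g\notin\cM$, a small step against that gradient would lower the sum. Therefore $g\in\cM$, and comparison with the value at $f$ gives $\theta\|g-f\|\le\sqrt{\cE^-(f)}$. Now let $\theta\uparrow1$.
\end{proof}

\begin{lem}\label{l:fkg}
For $g,h\in\cM$ we have $\Cov_\pi(g,h)\ge-\sqrt{p\Var_\pi g\Var_\pi h}$.
\end{lem}

\begin{proof}
Let $\alpha_s\equiv\pi(g\le s)$ and $\beta_t\equiv\pi(h\le t)$. The subsets $\{g\le s\}$ and $\{h\le t\}$ of $A$ are down-sets of the cube. Harris's inequality~\cite{harris} for $\nu$ therefore gives $\pi(g\le s,h\le t)\ge(1-p)\alpha_s\beta_t$. This probability is also at least $\alpha_s+\beta_t-1$. Hence
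\[
 \Cov_\pi(g,h)=\iint\big[\pi(g\le s,h\le t)-\alpha_s\beta_t\big]\,ds\,dt\ge-\iint\min\big\{p\alpha_s\beta_t,(1-\alpha_s)(1-\beta_t)\big\}\,ds\,dt.
\]
We may assume that $p>0$ and integrate only over $\alpha_s,\beta_t\in(0,1)$. Put $y_s\equiv\alpha_s/(1-\alpha_s)$ and $z_t\equiv(1-\beta_t)/(p\beta_t)$. The last integrand equals $p(1-\alpha_s)\beta_t\min(y_s,z_t)$, while
\begin{align*}
 \iint(1-\alpha_s)(1-\alpha_{s'})\min(y_s,y_{s'})\,ds\,ds'&=\Var_\pi g,\\
 \iint\beta_t\beta_{t'}\min(z_t,z_{t'})\,dt\,dt'&=p^{-1}\Var_\pi h.
\end{align*}
The lemma follows from the Cauchy--Schwarz inequality for the positive semidefinite kernel $\min(y,z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}, Part 2}

\begin{proof}[Proof of Proposition~\ref{p:sqrt}]
Let $\pi(f)=0$ and $\|f\|=1$. Let $g$ and $h$ be the projections of $f$ and $-f$ onto $\cM$. Since $\cM$ is a convex cone containing all constants, $g$ and $h$ have mean zero, $\ip fg=\|g\|^2$ and $\ip{-f}h=\|h\|^2$. Put $S\equiv\|g\|^2+\|h\|^2$. By Lemma~\ref{l:fkg},
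\[
 S^2=\ip f{g-h}^2\le\|g-h\|^2\le(1+\sqrt p)S,
\]
so $S\le1+\sqrt p$. By Lemma~\ref{l:directed},
\[
 \cE(f)\ge\|f-g\|^2+\|f+h\|^2=2-S\ge1-\sqrt p.\qedhere
\]
\end{proof}

Part~2 of Theorem~\ref{t:main} follows from Lemma~\ref{l:fibre}, Proposition~\ref{p:sqrt}, and Proposition~\ref{p:local} with $\epsilon_a=\sqrt{p_a}$.

\section{The uniform measure}\label{s:uniform}

We now take $\nu$ to be uniform and remove the square root. We make no attempt to optimize constants.

\begin{thm}\label{t:cube}
There is an absolute constant $p_0>0$ such that $\gap(\pi)\ge1-160p$ for every $k$ and every down-set $A\subseteq\{0,1\}^k$ with $p\le p_0$.
\end{thm}

Let $\chi_v\equiv2x_v-1$. For $c\in\R^k$, with Euclidean norm $|c|$, let $\ell_c\equiv\sum_vc_v\chi_v$. The set where $v$ is blocked is $A^v\equiv\{x\in A:x^{v,1}\notin A\}$, and we define the boundary sum
\[
 T_c(f)\equiv\sum_vc_v\,\E[\one_{A^v}f].
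\]
Pairing $x^{v,0}$ with $x^{v,1}$ whenever both lie in $A$ gives
\[
 \cE(f,g)=\frac12\sum_v\E[\one_Ax_v\nabla_vf\,\nabla_vg],\qquad\ip{\chi_v}f=\E[\one_Ax_v\nabla_vf]-\E[\one_{A^v}f].
\]
Consequently
\begin{equation}\label{e:parts}
 T_c(f)=\sum_vc_v\E[\one_Ax_v\nabla_vf]-\ip{\ell_c}f=\cE(\ell_c,f)-\ip{\ell_c}f.
\end{equation}

\subsection{A trace inequality}

The next lemma is a dimension-free analogue of the trace inequality for Lipschitz domains. As in the classical proof, we sum by parts along a direction transverse to the boundary.

\begin{lem}\label{l:trace}
For all $c\in\R^k$ and $r:A\to\R$, \ $T_c(r)^2\le6p\,|c|^2\big(3\|r\|^2+2\cE(r)\big)$.
\end{lem}

\begin{proof}
It suffices to bound $T_c(|r|)$ when $|c|=1$ and all $c_v\ge0$. Define
\[
 w(t)\equiv\tfrac12\big(t+\sqrt{t^2+4}\big),\qquad u(t)\equiv1/w(t)=w(t)-t.
\]
Both functions are positive and $1$-Lipschitz, $w$ is increasing, and
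\begin{equation}\label{e:w}
 w^2-tw=1,\qquad tu=1-u^2\le1,\qquad|(\log u)'|=(t^2+4)^{-1/2}\le\tfrac12.
\end{equation}
Put $W\equiv w(\ell_c)$ and $U\equiv u(\ell_c)$. By Cauchy--Schwarz, $T_c(|r|)^2\le T_c(Wr^2)\,T_c(U)$. We bound the two factors in turn.

Let $x\in A$ have $x_v=1$, and let $x'\equiv x^{v,0}$. Then
\begin{align*}
 \nabla_v(Wr^2)(x)&=\big(W(x)-W(x')\big)r(x)^2+W(x')\big(r(x)^2-r(x')^2\big)\\
 &\le2c_vr(x)^2+2W(x)|r(x)|\,|\nabla_vr(x)|.
\end{align*}
Multiplying by $c_v$ and summing, we find that on $A$,
\[
 \sum_vc_vx_v\nabla_v(Wr^2)\le2r^2+2W|r|\Big(\sum_vx_v(\nabla_vr)^2\Big)^{1/2}\le(2+W^2)r^2+\sum_vx_v(\nabla_vr)^2.
\]
By \eqref{e:parts} and \eqref{e:w},
\[
 T_c(Wr^2)\le\E\big[\one_A(2+W^2-\ell_cW)r^2\big]+2\cE(r)=3\|r\|^2+2\cE(r).
\]

For the second factor we sum by parts over the up-set $B\equiv A^c$. Let $B^v\equiv\{x^{v,1}:x\in A^v\}$. Pairing $x^{v,0}$ with $x^{v,1}$ whenever both lie in $B$ gives
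\[
 \E[\one_B\chi_vU]=\E[\one_{B^v}U]+\E\big[\one_B(1-x_v)\big(U(x^{v,1})-U(x)\big)\big]\ge\E[\one_{B^v}U]-c_vp,
\]
because $U$ changes by at most $2c_v$ and $\E[\one_B(1-x_v)]\le p/2$. By \eqref{e:w} we also have $U(x^{v,0})\le e\,U(x^{v,1})$. Therefore
\[
 T_c(U)\le e\sum_vc_v\E[\one_{B^v}U]\le e\big(\E[\one_B\ell_cU]+p\big)\le2ep\le6p.\qedhere
\]
\end{proof}

\subsection{Functions orthogonal to the affine functions}

We first show that a function of small energy cannot concentrate on a small up-set. The proof uses the domination of the dynamics by the free walk, which also underlies~\cite{hsz}.

\begin{lem}\label{l:hardy}
For every increasing $Y:\{0,1\}^k\to\R$ and every $f:A\to\R$,
\[
 \ip f{Yf}\le\cE(f)+\tfrac12\log\E[e^{2Y}]\cdot\|f\|^2.
\]
\end{lem}

\begin{proof}
Let $\Lambda(A)$ be the largest eigenvalue of $Y-L$ acting on functions on $A$. We must show that $\Lambda(A)\le\frac12\log\E e^{2Y}$. Let $X_t$ be the continuous-time chain with generator $-L$. By the Feynman--Kac formula,
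\[
 \Lambda(A)=\lim_{t\to\infty}\frac1t\log\max_{x\in A}\mathbf E_x\exp\int_0^tY(X_s)\,ds.
\]
In this chain each coordinate receives a fair bit at rate one, and a $1$ is replaced by $0$ if it would lead out of $A$. The free walk on the cube, run from the same state with the same clocks and bits, stays above $X_t$. Since $Y$ is increasing, $\Lambda(A)\le\Lambda(\{0,1\}^k)$.

On the whole cube, let $\E f^2=1$. The variational formula for entropy gives $2\E[Yf^2]\le\Ent(f^2)+\log\E e^{2Y}$. Gross's logarithmic Sobolev inequality~\cite{gross} states that $\Ent(f^2)\le2\cE(f)$, which completes the proof.
\end{proof}

The proof of the next lemma applies Proposition~\ref{p:sqrt} to sections of $A$, a device also used by Chen and Peres~\cite{cp}.

\begin{lem}\label{l:second}
There is an absolute constant $p_0>0$ such that if $p\le p_0$ and $\ip r1=\ip r{\chi_v}=0$ for all $v$, then $\|r\|^2\le\frac45\cE(r)$.
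\end{lem}

\begin{proof}
Extend $r$ by zero to the cube. For a set $S$ of coordinates, define
\[
 p_S\equiv\P(A^c\mid x_S),\qquad m_S\equiv\E[r\mid x_S],\qquad s_S\equiv\E[r^2\mid x_S].
\]
Fix $x_S$ with $p_S<1$. The corresponding section of $A$ is a down-set of measure $1-p_S$. By Cauchy--Schwarz, $m_S^2\le(1-p_S)s_S$, and so $m_S^2/(1-p_S)\le m_S^2+p_Ss_S$. Proposition~\ref{p:sqrt} applied to the section gives
\[
 \sum_{v\notin S}\E[\one_A(D_vr)^2\mid x_S]\ge(1-\sqrt{p_S})\Big(s_S-\frac{m_S^2}{1-p_S}\Big)\ge s_S-m_S^2-2\sqrt{p_S}\,s_S.
\]
If $p_S=1$, the two outer expressions both vanish.

Now average over $x_S$ and over a uniformly random set $S$. The Fourier coefficients $\hat r(I)$ vanish for $|I|\le1$, so the average of $m_S^2$ is $\sum_I2^{-|I|}\hat r(I)^2\le\frac14\|r\|^2$. Letting $Y(x)$ be the average of $\sqrt{p_S(x)}$ over $S$, we obtain
\[
 \tfrac12\cE(r)\ge\tfrac34\|r\|^2-2\ip r{Yr}.
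\]
The function $Y$ is increasing, takes values in $[0,1]$, and has $\E Y\le\sqrt p$. Thus $\E e^{80Y}\le1+e^{80}\sqrt p$, which is at most $e^2$ if $p_0$ is small. Lemma~\ref{l:hardy} applied to $40Y$ then gives $2\ip r{Yr}\le\frac1{20}(\cE(r)+\|r\|^2)$. We conclude that $\frac{11}{20}\cE(r)\ge\frac7{10}\|r\|^2$, which implies the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}, Part 1}

\begin{proof}[Proof of Theorem~\ref{t:cube}]
Decrease $p_0$ if necessary so that $\sqrt{3p_0}\le1/20$. Let $f:A\to\R$. After subtracting a constant we may write $f=\ell_c+r$ on $A$, where $r$ is orthogonal to $1$ and to every $\chi_v$. By \eqref{e:parts},
\[
 \cE(f)-\|f\|^2=\big[\cE(\ell_c)-\|\ell_c\|^2\big]+2T_c(r)+\big[\cE(r)-\|r\|^2\big].
\]
We have $\cE(\ell_c)=\sum_vc_v^2\,\P(x^{v,1}\in A)\ge(1-2p)|c|^2$ and $\|\ell_c\|^2\le|c|^2$, so the first bracket is at least $-2p|c|^2$. The second bracket is at least $\frac15\cE(r)$ by Lemma~\ref{l:second}. By Lemmas~\ref{l:trace} and~\ref{l:second},
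\[
 2|T_c(r)|\le2|c|\sqrt{30p\,\cE(r)}\le150p|c|^2+\tfrac15\cE(r).
\]
Hence $\cE(f)-\|f\|^2\ge-152p|c|^2$. Since $\E\ell_c^4\le3|c|^4$, Cauchy--Schwarz gives
\[
 \|f\|^2\ge\|\ell_c\|^2=|c|^2-\E[\one_{A^c}\ell_c^2]\ge(1-\sqrt{3p})|c|^2\ge\tfrac{19}{20}|c|^2.
\]
It follows that $\cE(f)\ge(1-160p)\|f\|^2\ge(1-160p)\|f-\pi(f)\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, Part 1]
Take $c\equiv\min(p_0,1/320)$. By Lemma~\ref{l:fibre} and Theorem~\ref{t:cube}, Proposition~\ref{p:local} applies with $\epsilon_a=160p_a$. The mixing time bound follows from \eqref{e:mix}, since $\pi(x)\ge2^{-n}$ on $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:is}]
The linear case is immediate. In a random regular hypergraph, with high probability every ball of a given fixed radius in the incidence graph contains at most one cycle~\cite[Section~5]{hsz}. On this event, whenever two hyperedges share two vertices, merge them into one hyperedge carrying both constraints. The merged pairs are far apart and no other hyperedge meets one of them twice, so the new hypergraph is linear. The measure $\pi$ is unchanged, and $\sum_{a\in\pd v}p_a\le(\Delta+1)2^{-k}\le c$.
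\end{proof}

\section{General two-spin systems}\label{s:soft}

\subsection{Rapid mixing}

The gap bound in Part~1 of Theorem~\ref{t:soft} is the case $\Phi_a=b\Phi/\Delta$ of the following result, whose constants do not depend on the arities.

\begin{thm}\label{t:softgap}
Let $\pi\propto\nu\prod_ae^{\Phi_a}$ on a linear hypergraph. Then
\[
 \gap(\pi)\ge1-\max_v\sum_{a\in\pd v}\big(\tau(\Phi_a)+20\|\Phi_a\|_\infty^2\big).
\]
\end{thm}

\begin{proof}
By linearity, each $\pi_a^x$ is a product measure reweighted by $e^{\Phi_a}$. In view of Proposition~\ref{p:local}, it is enough to treat a single hyperedge. So let $\pi=e^\Phi\nu/Z$ on $\{0,1\}^k$, and put $\beta\equiv\|\Phi\|_\infty$ and $\tau\equiv\tau(\Phi)$. In this proof expectations and norms refer to $\nu$.

Suppose that $g_v=c_v(x_v-q_v)/\sqrt{q_v(1-q_v)}$ and $\ell=\sum_vg_v$. Then $\E[\Phi\sum_{u\ne v}g_ug_v]$ is the quadratic form at $c$ of the matrix in \eqref{e:tau} with $m=q$, and $\|\ell\|=|c|$. Therefore
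\begin{equation}\label{e:hess}
 \E\Big[\Phi\sum_{u\ne v}g_ug_v\Big]\le\tau\|\ell\|^2.
\end{equation}
The same identity shows that $\tau\le2\beta$, because $\E|\ell^2-\sum_vg_v^2|\le2|c|^2$ for every $q$. Also $\tau\ge0$, as the matrix has zero trace.

Direct comparison with $\nu$ gives $\gap(\pi)\ge e^{-2\beta}\ge1-2\beta$, which suffices if $\beta\ge1/10$. Assume that $\beta<1/10$, and let $\E f=0$. Write $P_vf\equiv f-\E[f\mid(x_u)_{u\ne v}]$. Since $f-D_vf$ does not depend on $x_v$, we have $\E[D_vf\,P_vf]=\|P_vf\|^2$. Using $e^\Phi s^2\ge2st-e^{-\Phi}t^2$, we get
\[
 Z\sum_v\pi\big((D_vf)^2\big)\ge\sum_v\E\big[(2-e^{-\Phi})(P_vf)^2\big]\ge\sum_v\E\big[(1+\Phi-\beta^2)(P_vf)^2\big].
\]
On the other hand,
\[
 Z\Var_\pi f\le S\equiv\E[e^\Phi f^2]\le\E\big[(1+\Phi+\beta^2)f^2\big].
\]

Write $f=\ell+r$, where $\ell=\sum_vg_v$ and $g_v=\E[f\mid x_v]$, and put $R\equiv\sum_v\|P_vr\|^2$. The orthogonal expansion of $r$ has only terms of degree at least two. So $R\ge2\|r\|^2$ and $\sum_v\|P_vf\|^2=\|\ell\|^2+R$. Pointwise,
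\[
 \sum_v(P_vf)^2-f^2=-\sum_{u\ne v}g_ug_v+2\Big(\sum_vg_vP_vr-\ell r\Big)+\Big(\sum_v(P_vr)^2-r^2\Big).
\]
The mean of this function is at least $R/2$. By \eqref{e:hess} and Cauchy--Schwarz, its inner product with $\Phi$ is at least $-\tau\|\ell\|^2-4\beta\|\ell\|\sqrt R-\frac32\beta R$. Hence
\begin{align*}
 Z\sum_v\pi\big((D_vf)^2\big)-S&\ge\big(\tfrac12-\tfrac32\beta-2\beta^2\big)R-4\beta\|\ell\|\sqrt R-(\tau+2\beta^2)\|\ell\|^2\\
 &\ge-(\tau+15\beta^2)\|\ell\|^2,
\end{align*}
where we minimized over $R$, whose coefficient is at least $0.33$. Finally $\|\ell\|^2\le\|f\|^2\le e^\beta S$, and $e^\beta(\tau+15\beta^2)\le\tau+20\beta^2<1$ because $\tau\le2\beta<1/5$. This gives $\gap(\pi)\ge1-\tau-20\beta^2$.
\end{proof}

\subsection{Hardness}

As in~\cite{sly,slysun}, we use gadgets with coexisting phases to encode MAX-CUT. Since the degree is large, mean-field estimates are enough.

\begin{lem}\label{l:gadget}
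Let $w\in(0,1]$ and $\eta>0$. For all large $\Delta$, and all $N$ large in terms of $\Delta$, there is a linear $k$-partite hypergraph with parts of size $N$ and maximal degree at most $w\Delta$ such that
\[
 \Big|\frac1\Delta\sum_a\Phi(x_{\pd a})-wN\Phi(m(x))\Big|\le\eta N\quad\text{for all }x.
\]
Here $m_i(x)$ is the fraction of ones in the $i$th part.
\end{lem}

\begin{proof}
Fix a small $\delta>0$. Choose $M\equiv\lfloor(1-\delta)w\Delta N\rfloor$ independent hyperedges, each consisting of one uniform vertex from each part. For fixed $x$, each $\Phi(x_{\pd a})$ has mean $\Phi(m(x))$. By Hoeffding's inequality, their sum differs from its mean by more than $\delta\Delta N$ with probability at most $2\exp(-\delta^2\Delta N/(2\|\Phi\|_\infty^2))$. For large $\Delta$, the probability that this happens for one of the $2^{kN}$ configurations is below $1/4$.

Delete each hyperedge that contains a vertex of degree above $w\Delta$ or shares two vertices with another hyperedge. A given hyperedge is deleted with probability at most
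\[
 k\,\P\big(1+\mathrm{Bin}(M-1,1/N)>w\Delta\big)+k^2M/N^2,
\]
which is below $\delta/4$ for large $\Delta$ and then large $N$. So with probability at least $3/4$ we delete at most $\delta\Delta N$ hyperedges. When both good events hold, the total error is at most $\delta N+(2\delta N+1)\|\Phi\|_\infty$. This is at most $\eta N$ if $\delta$ is small and $N$ is large.
\end{proof}

A \emph{template} is a linear $k$-uniform hypergraph with ordered hyperedges, fields $h_i$, and weights $w_a>0$ satisfying $\sum_{a\in\pd i}w_a\le1$ at every vertex $i$. With $H$ the binary entropy function, set
\[
 \Psi\equiv\max_m\Big[b\sum_aw_a\Phi(m_{\pd a})+\sum_i\big(H(m_i)+h_im_i\big)\Big],
\]
where each $m_i$ ranges over $[0,1]$. Replace each vertex of the template by $N$ vertices with the same field, and each hyperedge $a$ by the hypergraph of Lemma~\ref{l:gadget} with $w=w_a$. The result is linear and has maximal degree at most $\Delta$, so it is an instance of \eqref{e:soft}.

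Suppose that the weights and fields come from fixed finite sets, and that the template has $t$ vertices and hyperedges in total. Group the configurations by their fractions of ones. The bounds $e^{NH(m)}/(N+1)\le\binom N{mN}\le e^{NH(m)}$, with the uniform continuity of $H$ and $\Phi$, give
\begin{equation}\label{e:mf}
 \big|N^{-1}\log Z-\Psi\big|\le2\eta t
\end{equation}
for all large $N$, uniformly in the template.

\begin{proof}[Proof of Theorem~\ref{t:soft}, Part 2]
Choose $w<1$ with $wb\tau(\Phi)>1$, and let $g_0(m)\equiv wb\Phi(m)+\sum_iH(m_i)$ on $[0,1]^k$. Since $H''(s)=-1/(s(1-s))$, the Hessian of $g_0$ has a positive eigenvalue at some interior point. So $g_0$ lies strictly below its concave envelope at some interior point $m^*$. Take an affine function supporting the envelope at $m^*$. Then $m^*$ is a convex combination of points where $g_0$ touches this affine function, and there are at least two such points. In other words, for some $h\in\R^k$ the function $g(m)\equiv g_0(m)+h\cdot m$ attains its maximum $g^*$ more than once. Choose a coordinate $j$ that is not constant on the set of maximizers, and write its extreme values on that set as $\bar m\pm\rho$, with $\rho>0$.

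Since $\Phi$ is not ferromagnetic, we can fix all but two of its coordinates to values $z\in\{0,1\}^{k-2}$ so that it becomes $-Jss'$ plus an affine function of the remaining coordinates $s,s'$, with $J>0$.

Let $K$ be a cubic graph on $n_0$ vertices and let $0<\epsilon\le(1-w)/3$. We build a template. For each vertex $u$ of $K$, take $k$ vertices with fields $h$, forming a hyperedge of weight $w$. Call the $j$th of them the port of $u$. For each edge $uu'$ of $K$, add a hyperedge of weight $\epsilon$. It has the ports of $u$ and $u'$ in the two special positions, and $k-2$ new vertices, with field $+h_0$ where $z$ equals $1$ and $-h_0$ where $z$ equals $0$. This template is linear.

Fixing the variables of the new vertices to $z$ changes $\Psi$ by $o(1)n_0$ as $h_0\to\infty$, because $\sup_{0\le s\le1}[H(s)+Cs-h_0s]\to0$ for every constant $C$. We adjust the fields of the ports so that, once these variables are fixed, the quantity to be maximized is a constant multiple of $n_0$ plus
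\[
 \sum_ug(m^u)-\epsilon bJ\sum_{uu'}(m_j^u-\bar m)(m_j^{u'}-\bar m),\qquad m^u\in[0,1]^k.
\]
Let $\Psi'$ be the maximum of this expression, and put $Q\equiv2\cut(K)-3n_0/2$. We claim that for each $\kappa>0$ and all small enough $\epsilon$, independently of $K$,
\begin{equation}\label{e:cut}
 \rho^2Q\le\frac{\Psi'-n_0g^*}{\epsilon bJ}\le(\rho+\kappa)^2Q.
\end{equation}
For the lower bound, take maximizers of $g$ with $m_j^u=\bar m\pm\rho$ according to a maximum cut. For the upper bound, compactness gives $\gamma>0$ such that $g(m)\le g^*-\gamma$ whenever $|m_j-\bar m|\ge\rho+\kappa$. If $6\epsilon bJ<\gamma$, then replacing any such $m^u$ by a maximizer of $g$ increases the expression. So at the optimum $|m_j^u-\bar m|\le\rho+\kappa$ for all $u$. The sum over edges is multilinear, so its extreme values over this range occur at corners. This proves \eqref{e:cut}.

MAX-CUT on cubic graphs is APX-hard~\cite{ak}. Thus for some $\theta>0$ it is NP-hard to estimate $\cut(K)$ within $\theta n_0$. Choose $\kappa,\epsilon,h_0,\eta$ in this order, then any large $\Delta$, and then $N$, all independently of $K$. The instance has $n=O(Nn_0)$ vertices and is built in polynomial time from two fixed hypergraphs. By \eqref{e:mf} and \eqref{e:cut}, an estimate of $\log Z$ within $c'n$ determines $\cut(K)$ within $\theta n_0$, provided that $c'$ is small. Rounding the fields and the other constants to nearby rationals adds an error that is an arbitrarily small multiple of $n$.
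\end{proof}

\begin{rmk}
For pair interactions, Dobrushin's condition gives rapid mixing when $b\|\Phi\|_\infty<1$. With higher arity, hardness can begin earlier. Let $\Phi=-1$ if $\sum_ix_i\in\{1,2\}$ and $\Phi=1$ otherwise. As a function of $\sum_ix_i$, its second differences are $2,2,-2,0,0,\dots$. Taking all $m_i=1/k$ in \eqref{e:tau} and using the Poisson limit gives $\tau(\Phi)\ge3/e-o(1)$ as $k\to\infty$. So every value of $b\|\Phi\|_\infty$ above $e/3$ is NP-hard for some interaction.
\end{rmk}

\section{From sampling to counting}\label{s:count}

We use the self-reduction of Jerrum, Valiant and Vazirani~\cite{jvv}. Label the vertices $1,\dots,n$.

\begin{proof}[Proof of Corollary~\ref{c:fpras}]
Writing $0$ for the all-zero configuration, we have
\[
 \frac{\nu(0)}{\nu(\Omega)}=\prod_{i=1}^n\pi(x_i=0\mid x_1=\dots=x_{i-1}=0).
\]
Each factor is at least $1/2$, because $\Omega$ is a down-set and $q_i\le1/2$. Fixing vertices to $0$ leaves a monotone system on a linear hypergraph, and by the argument of Lemma~\ref{l:fibre} it does not increase any $p_a$. So Theorem~\ref{t:main} bounds the gap of each conditional measure below by a constant. Each of these measures gives the zero configuration mass at least $2^{-n}$. By \eqref{e:mix}, we can therefore sample it within total variation distance $\delta$ in $O(n(n+\log(1/\delta)))$ steps.

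Estimate each factor by an empirical frequency from $M=\lceil Cn/\epsilon^2\rceil$ independent samples. With exact samples, the product of the estimates would be unbiased with relative variance at most $(1+1/M)^n-1$. For a large constant $C$, Chebyshev's inequality then gives $\nu(\Omega)$ within a factor $1\pm\epsilon$ with probability at least $7/8$. Taking $\delta=1/(8nM)$, the use of approximate samples lowers this probability by at most $1/8$.
\end{proof}

The FPRAS in Part~1 of Theorem~\ref{t:soft} is obtained in the same way. Fixing spins to any values increases neither $\tau(\Phi_a)$ nor $\|\Phi_a\|_\infty$, so Theorem~\ref{t:softgap} applies to every conditional measure. A configuration that is most likely under $\nu$ has conditional mass $e^{-O(n)}$ and serves as the starting state. At each stage we first use $O(\log n)$ samples to select a value of $x_i$ whose conditional probability is at least $1/3$, and then estimate that probability from fresh samples as above. This produces a configuration $x$ and an estimate of $\pi(x)$, and hence of $Z$.

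\end{document}
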